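\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title[Generic Type I singularities]{Generic Singularities of Mean Curvature Flow: the Type I Case in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
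We prove Huisken's genericity conjecture for Type I singularities in every dimension. In any foliation by closed embedded hypersurfaces of $\R^{n+1}$, the leaves whose mean curvature flow ever develops a Type I singularity other than a round sphere or cylinder form a set of Hausdorff dimension zero. Nothing is assumed about entropy, uniqueness of tangent flows, or the number of lines that a tangent flow splits off.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A family of hypersurfaces $M_t^n\subset\R^{n+1}$ moves by mean curvature if
\[
\partial_t\mathbf x=\mathbf H .
\]
A closed embedded hypersurface becomes singular in finite time, and its evolution can be continued as a unit-regular integral Brakke flow. In this paper a \emph{flow} always means such a Brakke flow. A point $X=(x_0,t_0)$ is studied through the \emph{rescaled flow}
\begin{equation}\label{eq:rescaled}
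M^X_\tau=e^{\tau/2}\bigl(M_{t_0-e^{-\tau}}-x_0\bigr).
\end{equation}
By Huisken's monotonicity formula \cite{Hui90}, its subsequential limits as $\tau\to\infty$ are weak self-shrinkers, and these generate the tangent flows at $X$.

Han and Wang \cite{HW1,HW2} proved that, for $n\geq3$, a bound on $\int_{M_t}|A|^n$ forces the limits at the first singular time to be smooth closed shrinkers of multiplicity one. Their hypothesis excludes limits that split off a line. In general there are far too many shrinkers to classify, but Huisken conjectured that almost none of them matter \cite[Problem 8]{Ilm03}: \emph{for generic initial data, every singular point is cylindrical}. Here $X$ is \emph{cylindrical} if a limit of \eqref{eq:rescaled} is a rotation of $\mathbb S^{n-k}(\sqrt{2(n-k)})\times\R^k$, $0\leq k<n$, with multiplicity one. The limit is then unique \cite{CIM,CM15}.

Colding and Minicozzi \cite{CM12} identified these as the stable singularity models. In $\R^3$ the conjecture follows from the work of Chodosh--Choi--Mantoulidis--Schulze \cite{CCMS} and Chodosh--Choi--Schulze \cite{CCS}, together with the multiplicity one theorem of Bamler--Kleiner \cite{BK}; see \cite{DHS} for a recent refinement. Closed and asymptotically conical models are perturbed away in \cite{CCMS} and, by dynamical methods, by Sun--Xue \cite{SX1,SX2}. The result closest to ours is that of Chodosh--Mantoulidis--Schulze \cite{CMS}. They prove the conjecture in $\R^4$ and $\R^5$ for entropy at most $2$, or under a strong multiplicity one hypothesis, and in $\R^6$ for entropy at most that of the circle. To remove a model $\Sigma\times\R^k$, their method requires
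\begin{equation}\label{eq:CMS}
k<2\mu_1(\Sigma),
\end{equation}
where $\mu_1$ is the top eigenvalue of the stability operator. The general bound available is $\mu_1>1$, which gives \eqref{eq:CMS} only for $k\leq2$. This obstruction is present even if $\Sigma$ is closed and the singularity is of Type I.

We remove the restriction on $k$ for Type I singularities, and for a somewhat larger class.

\begin{definition}\label{def:typeI}
A point $X$ is \emph{weakly of Type I} if there are $a>\frac12$ and $C<\infty$ such that, for all large $\tau$, the rescaled flow $M^X_\tau$ is smooth, embedded and of multiplicity one in $B_{\tau^a}$, with $|A|\leq C$ there.
\end{definition}

The usual bound $|A|^2\leq C/(t_0-t)$ near $X$ gives this on a ball of radius $ce^{\tau/2}$.

\begin{theorem}\label{thm:main}
Let $n\geq2$, and let $\{M^s\}_{s\in[-1,1]}$ be a smooth foliation of a region of $\R^{n+1}$ by closed embedded hypersurfaces. There is a set $Z\subset[-1,1]$ of Hausdorff dimension zero with the following property. If $s\notin Z$, then every weakly Type I singular point of every flow starting from $M^s$ is cylindrical.
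\end{theorem}

The theorem applies at all singular times, whatever other singularities the flow has.

\begin{corollary}\label{cor:generic}
For a $C^\infty$-residual set of closed embedded hypersurfaces in $\R^{n+1}$, $n\geq2$, every weakly Type I singular point of the flow is cylindrical. In particular, if such a flow satisfies $|A|^2\leq C/(T-t)$ up to its first singular time $T$, then all its singularities at time $T$ are round spheres or cylinders.
\end{corollary}

Definition~\ref{def:typeI} allows Type II behavior outside $B_{\tau^a}$. It holds automatically when the rescaled flow converges quickly.

\begin{proposition}\label{prop:exp}
Suppose that $M^X_\tau$ converges locally smoothly, with multiplicity one, to an embedded shrinker with bounded second fundamental form, and that the convergence is exponentially fast on each compact set. Then $X$ is weakly of Type I.
\end{proposition}

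\begin{remark}
We do not prove the full conjecture. Points that are not weakly of Type I, such as those with a singular or multiple tangent flow, are not treated here.
\end{remark}

As in \cite{CCMS,CMS}, we start from the fact that near a noncylindrical shrinker, disjoint flows separate faster than any translation in spacetime can compensate. Roughly speaking, the leaf parameter $s$ is then H\"older continuous of order $2\mu_1$ on the set of noncylindrical singular points, and this set has dimension at most $k$. Covering it by balls leads to \eqref{eq:CMS}; compare \cite{FRS}. Whitney's example \cite{Whi35} shows that H\"older information alone can give no more. We need an analogue of Sard's theorem for smooth functions.

The first difficulty is to find the smoothness. The flows need not depend smoothly on $s$, because they may already have passed through singularities. However, \eqref{eq:rescaled} depends smoothly on the center $X$. We therefore cover the singular points by charts in the space of centers, along which the rescaled flow has small derivatives up to a high order. Unlike balls, these charts may be very long compared with the current scale. As $\tau$ increases we renew them by the reparametrization method of Yomdin \cite{Yom87} and Gromov \cite{Gro}. On each chart the singular points are almost critical for the coefficient of the top eigenfunction, while a change of $s$ essentially adds a constant to that coefficient. Yomdin's quantitative Sard theorem \cite{Yom83} then leaves very few possible values of $s$.

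The second difficulty is to keep the number of charts small. Tangent flows are not known to be unique, so the spectrum may drift, and there need be no center manifold. We use only that the total drop of Gaussian area is finite. At most times the rescaled flow then rests near a single shrinker long enough to show that two nearby singular orbits cannot separate exponentially. Hence the number of charts grows at an arbitrarily small exponential rate.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec2} contains geometric preliminaries and the two results we need from real algebraic geometry. Section~\ref{sec3} proves estimates for the linearized flow, and Proposition~\ref{prop:exp}. Section~\ref{sec4} constructs the charts. Section~\ref{sec5} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:generic}.

\medskip
\noindent\textbf{Notation and conventions.}
\begin{itemize}
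\item $B_r\subset\R^{n+1}$ is centered at the origin, $\langle y\rangle=(1+|y|^2)^{1/2}$, and $\nu$ is a unit normal.
\item All flows have entropy at most a fixed number $\lambda_0$. The Gaussian area is $F(N)=(4\pi)^{-n/2}\int_Ne^{-|y|^2/4}$.
\item On a rescaled flow, $\square=\frac d{d\tau}-\Delta$, where the time derivative follows the trajectories $\partial_\tau y=\mathbf H+y/2$. Thus $\square|y|^2=|y|^2-2n$.
\item $\cG$ is the set of hyperplanes through the origin and round shrinking spheres and cylinders.
\item $d=n+2$ is the dimension of spacetime, and $Q=[0,1]^d$.
\end{itemize}

\section{Preliminaries}\label{sec2}

\subsection{Flows with bounded geometry}

We use the following standard facts. Flows with bounded entropy are subsequentially compact \cite{Ilm94,SW}. Convergence to a smooth multiplicity one flow is smooth \cite{Whi05,SW}. The distance between the supports of two compact flows is nondecreasing \cite[\S10]{Ilm94}.

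A rescaled flow is \emph{$\Lambda$-bounded} in a ball during a time interval if it is smooth, properly embedded and of multiplicity one there, and at each of its points the two open tangent balls of radius $1/\Lambda$ miss the time slice inside the ball. All derivatives of $A$ are then bounded in the interior \cite{EH}. Each slice $N_\tau$ has a signed distance function $\mathsf d_N$ in the ball, which we choose continuously in $\tau$.

Let $\Lambda\geq1$. Fix a smooth odd nondecreasing function $\chi$ with $|\chi|\leq1$, such that $\chi(t)=t$ for $|t|\leq1/(8\Lambda)$ and $\chi'(t)=0$ for $|t|\geq1/(4\Lambda)$. For two $2\Lambda$-bounded rescaled flows $N$, $N'$ put
\[
w[N,N']=\chi(\mathsf d_{N'})\big|_N .
\]
This is defined whether or not $N'$ is a graph over $N$.

\begin{lemma}\label{lem:distance}
Away from the boundary of the ball, $w=w[N,N']$ satisfies $\square w=b\cdot\nabla w+cw$ with $|b|,|c|\leq C_*(n,\Lambda)$. Where $|w|<1/(8\Lambda)$ we have, with $S=D^2\mathsf d_{N'}$,
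\begin{equation}\label{eq:distance}
\square w=\Bigl(\tfrac12+\tr\bigl(S^2(I-wS)^{-1}\bigr)\Bigr)w+S(\nu,\nu),
\end{equation}
and
\[
|S(\nu,\nu)|\leq|S||\nabla w|^2,\qquad (1-|\nabla w|^2)S(\nu,\nu)=S(\nabla w,\nabla w).
\]
If $|w|$ is small in a unit neighborhood of an interior point, then $b$ and $c-|A|^2-\frac12$ are small at that point.
\end{lemma}

\begin{proof}
Before rescaling, the signed distance to a mean curvature flow satisfies $\partial_t\mathsf d=\tr(S(I-\mathsf dS)^{-1})$. Subtracting the trace of $S$ over $TN$ and rescaling gives \eqref{eq:distance}. The two relations for $S(\nu,\nu)$ follow from $S\,D\mathsf d=0$ and $\nabla w=D\mathsf d-\langle D\mathsf d,\nu\rangle\nu$. Where $|w|\geq1/(8\Lambda)$, the function $\square w$ is bounded, so it is a bounded multiple of $w$. Finally, if $w$ is small then so are $\nabla w$ and $\nabla^2w$, by interpolation, and hence so is $|S|^2-|A|^2$.
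\end{proof}

We enlarge $C_*$ so that $|A|^2+1\leq C_*$ on $2\Lambda$-bounded flows. The next lemma uses a simple case of the separation inequality of \cite{BK}.

\begin{lemma}\label{lem:separation}
If $X$ is weakly of Type I, there are $\Lambda$ and $a>\frac12$ such that $M^X_\tau$ is $\Lambda$-bounded in $B_{\tau^a}$ for all large $\tau$.
\end{lemma}

\begin{proof}
Take $a\leq1$ as in Definition~\ref{def:typeI}. Choose $\varrho>0$ so small that the component of $M^X_\tau\cap B_{4\varrho}(y)$ through $y$ is always a graph of small slope. Let $h(y,\tau)$ be the distance from $y$ to the rest of $M^X_\tau$. It has a positive lower bound on compact sets. Where $h<\varrho$, it is locally the minimum of the distances $\mathsf d$ to finitely many other sheets. By \eqref{eq:distance}, $\square\mathsf d\geq\mathsf d/2-C|\nabla\mathsf d|^2$. After decreasing $\varrho$, this gives $\square\sqrt{\mathsf d}\geq\frac14\sqrt{\mathsf d}$ for $\mathsf d<\varrho$.

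The function $\phi=1-4|y|^2\tau^{-2a}$ satisfies
\[
\square\phi=4\tau^{-2a}\bigl(2n-(1-2a/\tau)|y|^2\bigr)<\tfrac14\phi\quad\text{on }\{\phi>0\}
\]
for $\tau\geq\tau'$, if $\tau'$ is large. Choose $0<c<\sqrt\varrho$ with $\sqrt h>c\phi$ at time $\tau'$. The two differential inequalities exclude a first point of contact. Hence $h\geq c^2/2$ in $B_{\tau^a/4}$. Together with the curvature bound this proves the lemma, with a slightly smaller $a$.
\end{proof}

\begin{lemma}\label{lem:persistence}
Given $\Lambda,L\geq1$ and $\epsilon>0$, there is $\epsilon'>0$ with the following property. Let $r\geq1/\epsilon'$. Let the rescaled flow $N$ be $\Lambda$-bounded in $B_{e^Lr}$ on $[\tau-2,\tau+L+1]$, and let $N'$ be $2\Lambda$-bounded in $B_r$ on $[\tau-2,\tau]$. Suppose that in $B_r$, during $[\tau-1,\tau]$, each lies within distance $\epsilon'$ of the other. Then for $\sigma\in[-1,L]$, in the ball of radius $e^{\sigma/2}r/2$, the slice $N'_{\tau+\sigma}$ is a smooth multiplicity one graph over $N_{\tau+\sigma}$ with $C^2$ norm at most $\epsilon$.
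\end{lemma}

\begin{proof}
For $\sigma\leq0$ this is interpolation. Otherwise take counterexamples with $\epsilon'\to0$. Undo the rescaling so that $\tau$ corresponds to $t=-1$, and translate the point of failure to the spatial origin. In the limit we obtain a smooth complete flow with bounded curvature and a uniform tubular neighborhood, possibly empty, and a second flow that agrees with it for $-e<t\leq-1$.

Suppose they agree before a time $t_*$. Then at centers slightly later than $t_*$, the Gaussian density ratios of the second flow at a fixed small scale are at most slightly larger than one. By local regularity and unit regularity, it continues smoothly with bounded curvature past $t_*$. By the uniqueness theorem of Chen--Yin \cite{CY}, the two flows still agree. So they agree throughout, and the convergence is smooth. This is a contradiction.
\end{proof}

\subsection{Compact families of shrinkers}

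On a shrinker $\Sigma$, the Jacobi equation $\square w=(|A|^2+\frac12)w$ reads
\[
\partial_\tau w=\mathsf Lw,\qquad \mathsf L=\Delta-\tfrac12y\cdot\nabla+|A|^2+\tfrac12 .
\]
Let $\cS$ be a set of nonempty $\Lambda$-bounded shrinkers that is closed under locally smooth convergence and disjoint from $\cG$. Every such shrinker meets $\overline B_{\sqrt{2n}}$, so $\cS$ is compact. Put $\rho_0=\sqrt{2n}+2$.

\begin{lemma}\label{lem:spectrum}
On each $\Sigma\in\cS$, the operator $\mathsf L$ has discrete spectrum $\mu_1>\mu_2\geq\cdots$ in $L^2(e^{-|y|^2/4})$, with orthonormal eigenfunctions $\varphi_i$ and $\varphi_1>0$. There are $\kappa>0$, $\mu_*$ and $D$, depending only on $\cS$, such that
\[
1+2\kappa\leq\mu_1\leq\mu_*,\qquad \mu_1-\mu_2\geq2\kappa,\qquad \mu_{D+1}\leq0 .
\]
Along a convergent sequence in $\cS$, the eigenvalues converge, and the eigenfunctions subconverge without loss of $L^2$ norm. Any two points of $\Sigma\cap B_r$ are joined in $\Sigma$ by a path of length at most $C(\cS,r)$.
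\end{lemma}

\begin{proof}
The potential $|A|^2$ is bounded, and integration by parts on a shrinker gives
\[
\int|y|^2f^2e^{-|y|^2/4}\leq\int\bigl(4nf^2+16|\nabla f|^2\bigr)e^{-|y|^2/4}.
\]
So functions of bounded energy have uniformly small $L^2$ tails. This yields discreteness and the convergence statements. By the Frankel property \cite[Corollary C.4]{CCMS}, $\Sigma$ is connected, so $\mu_1$ is simple. Since $\Sigma\notin\cG$, its mean curvature changes sign, and therefore $\mu_1>1$ \cite[Theorems 0.17 and 9.36]{CM12}. The uniform bounds follow from compactness of $\cS$.
\end{proof}

\subsection{Critical values and reparametrization}

In the next two lemmas $m\geq2$, and $C$ depends only on $m$, $d$ and $D$.

\begin{lemma}[Yomdin \cite{Yom83}]\label{lem:sard}
Let $f\in C^m(Q)$ have derivatives of order $m$ bounded by $1$, and let $0<\vartheta\leq1$. Then $f(\{|Df|\leq\vartheta\})$ is covered by $C\vartheta^{-d/m}$ intervals of length $\vartheta$.
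\end{lemma}

\begin{lemma}[Yomdin \cite{Yom87}, Gromov {\cite[\S3]{Gro}}; see also \cite{Bur}]\label{lem:YG}
Let $g\in C^m(Q;\R^D)$ have derivatives of order $m$ bounded by $1$. Then $\{|g|\leq1\}$ is covered by the images of at most $C$ maps $\phi\in C^m(Q;Q)$ such that the derivatives of $\phi$ and $g\circ\phi$ of orders $1,\dots,m$ are bounded by $1$.
\end{lemma}

Neither lemma requires a bound on the lower derivatives of the given function.

\section{A priori estimates for the linearized flow}\label{sec3}

\subsection{A weighted maximum principle}

On a rescaled flow $N$ that is smooth near $\overline B_R$, consider
\begin{equation}\label{eq:linear}
\square w=b\cdot\nabla w+cw+f,\qquad |b|,|c|\leq C_* .
\end{equation}
The outward drift of the rescaled flow lets us control $w$ by its values in a fixed ball. Polynomial weights are used for the same purpose in \cite{BrK}.

\begin{lemma}\label{lem:max}
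For $K\geq1$ there are $q\geq2$, $\rho\geq\rho_0$ and $C$, depending only on $n,C_*,K$, with the following property. Let $r>0$ and $\omega=\langle y\rangle^q+e^{(|y|^2-r^2)/8}$. Let $w$ solve \eqref{eq:linear} in $B_R$ on $[\sigma_0,\sigma]$, with $|w|\leq\alpha\omega$ at time $\sigma_0$, with $|f|\leq\alpha'\omega$, and with $|w|\leq\alpha'\omega$ on $\partial B_R$. Then at time $\sigma$,
\begin{align}
|w|&\leq Ce^{C(\sigma-\sigma_0)}(\alpha+\alpha')\,\omega,\label{eq:crude}\\
|w|&\leq\Bigl(e^{-K(\sigma-\sigma_0)}\alpha+\alpha'+\sup_{\sigma'\in[\sigma_0,\sigma]}e^{-K(\sigma-\sigma')}\sup_{N_{\sigma'}\cap\overline B_\rho}|w|\Bigr)\omega.\label{eq:core}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal P=\square-b\cdot\nabla-c$. From $\square|y|^2=|y|^2-2n$ we get
\begin{align*}
\mathcal P\langle y\rangle^q&\geq\Bigl(\frac q2-C_*-\frac{C(n,C_*)q^2}{\langle y\rangle}\Bigr)\langle y\rangle^q,\\
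\mathcal Pe^{|y|^2/8}&\geq\Bigl(\frac{|y|^2}{16}-C(n,C_*)\langle y\rangle\Bigr)e^{|y|^2/8}.
\end{align*}
Take $q=2(K+C_*+2)$ and then $\rho$ large. Then $\mathcal P\omega\geq-C\omega$ everywhere, which gives \eqref{eq:crude}. Moreover $\mathcal P\omega\geq(K+1)\omega$ outside $B_\rho$. Let $E$ be the sum of the first and third terms in the bracket of \eqref{eq:core}. Comparing $\pm w$ with $(Ee^{K(\sigma-\tau)}+\alpha')\omega$ outside $B_\rho$ gives \eqref{eq:core}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
Let $\Sigma$ be the limit. Lemma~\ref{lem:separation}, applied to the static rescaled flow $\Sigma$, shows that $\Sigma$ is $\Lambda$-bounded for some $\Lambda$. Fix $\epsilon$ so small that graphs over $\Sigma$ of $C^2$ norm at most $\epsilon$ are $2\Lambda$-bounded. Let $\tau_R\geq0$ be the infimum of the times after which $M^X_\tau$ is always such a graph in $B_{2R}$.

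Apply \eqref{eq:core} to $w[M^X,\Sigma]$ from time $\tau_R+1$, with $K=1$, $r=R/2$, $\alpha=1$ and $\alpha'=e^{-R^2/16}$. For large $R$, the exponential convergence on $\overline B_\rho$ gives $|w|\leq1/R$ in $B_{R/2}$ for all $\tau\geq\tau_R+C\log R$. Lemma~\ref{lem:persistence}, with $r=R/3$ and $L=7$, now gives $\tau_{2R}\leq\tau_R+C'\log R$. Hence $\tau_R=O(\log^2R)$, and Definition~\ref{def:typeI} holds with $a=1$.
\end{proof}

\subsection{Choice of parameters}\label{sec:parameters}

From here to the end of Section~\ref{sec4}, fix $\Lambda$, $\cS$, exponents $\frac12<a'<a\leq1$, and $\eps\in(0,\frac14)$. A slice is \emph{$\delta$-close} to $\Sigma\in\cS$ if in $B_{1/\delta}$ it coincides with a normal graph over $\Sigma$ of $C^2$ norm at most $\delta$.

Suppose that $N$ is $2\Lambda$-bounded, and that on each time interval of length two it is $\delta$-close to some member of $\cS$. Let $w$ be a nowhere vanishing solution of \eqref{eq:linear} with $f=0$. Apply the Harnack inequality along the paths of Lemma~\ref{lem:spectrum}, once from $\overline B_r$ to $\overline B_{\rho_0}$ and then repeatedly within $\overline B_{\rho_0}$. For $\delta\leq\delta(r)$ and $\sigma'\leq\sigma-1$ this gives
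\begin{equation}\label{eq:harnack}
\sup_{N_{\sigma'}\cap\overline B_r}|w|\leq C(r)\,e^{K_0(\sigma-\sigma')}\inf_{N_\sigma\cap\overline B_{\rho_0}}|w| ,
\end{equation}
where $K_0\geq0$ depends only on $n,\Lambda,\cS$.

Put $K=K_0+4/\eps$, take $q,\rho$ from Lemma~\ref{lem:max}, and fix an integer $m\geq(\mu_*+1)/\eps$. Constants $C$ and $c$ may depend on all of these choices. They do not depend on the following three parameters, which are chosen later, in this order: a large time step $L$, a small $\delta$, and a final time $\tau_*\to\infty$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $\tau_*\to\infty$ with everything else fixed, and are uniform over the flows considered. Set
\[
\tau_1=\eps\tau_*,\qquad R=\tau_*^{a'},\qquad \eta=R^{-3q}.
\]
For $1\leq j\leq m$ define
\[
r_j=2^{-j}R,\qquad \omega_j=\langle y\rangle^q+e^{(|y|^2-r_j^2)/8},\qquad
\|w\|_{j,\tau}=\sup_{\sigma\in[\tau-1,\tau]}\ \sup_{N_\sigma\cap B_R}\frac{|w|}{\omega_j}.
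\]
These norms decrease with $j$, and we omit $j$ when it plays no role. In $B_{r_j}$ we have $\omega_j\leq2\langle y\rangle^q$. Since $R^2/\tau_*\to\infty$, for every fixed $p$,
\begin{equation}\label{eq:outer}
e^{p\tau_*}=o(\omega_j)\quad\text{outside }B_{3r_j/2}.
\end{equation}
This is where $a>\frac12$ is used.

If $N_\sigma$ is $\delta$-close to $\Sigma$, let $\pi$ be the nearest point projection to $N_\sigma$ and put
\[
\ell_i(w)(\sigma)=\int_{\Sigma\cap B_{1/(2\delta)}}w(\pi(y),\sigma)\,\varphi_i(y)\,e^{-|y|^2/4},\qquad 1\leq i\leq D .
\]
Then $|\ell_i(w)(\sigma)|\leq C\|w\|_\sigma$. If $N_\sigma$ is also $\delta$-close to $\Sigma'\in\cS$, with functionals $\ell_i'$, then Lemma~\ref{lem:spectrum} gives
\begin{equation}\label{eq:switch}
|\ell_1(w)(\sigma)-\ell_1'(w)(\sigma)|\leq\epsilon(\delta)\|w\|_\sigma,\qquad \epsilon(\delta)\to0\text{ as }\delta\to0 .
\end{equation}

\subsection{Linearization and invariant cones}

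Let $N$ be $2\Lambda$-bounded in $B_{2R}$ on $[\tau-2,\tau+L]$ and $\delta$-close to $\Sigma\in\cS$ on $[\tau-1,\tau+L]$. We say that $w$ is \emph{admissible of size $\alpha$}, with index $j$ and error $\delta_1$, if $\|w\|_{j,\tau}\leq\alpha$ and $w$ solves \eqref{eq:linear} in $B_R$ on $[\tau-\frac12,\tau+L]$ with
\begin{gather*}
|b|+\bigl|c-|A|^2-\tfrac12\bigr|\leq\delta_1\ \text{ in }B_{1/\delta_1},\\
|f|\leq\delta_1\alpha\omega_j\ \text{ in }B_R,\qquad |w|\leq\delta_1\alpha\omega_j\ \text{ on }\partial B_R .
\end{gather*}

\begin{lemma}\label{lem:linear}
For each $L\geq2$ there is $\delta_1(L)>0$ such that, if $\delta\leq\delta_1(L)$ and $\tau_*$ is large, every $w$ that is admissible of size $\alpha$ with error $\delta_1(L)$ satisfies
\begin{gather}
\bigl|\ell_i(w)(\tau+L)-e^{\mu_iL}\ell_i(w)(\tau)\bigr|\leq\alpha,\qquad 1\leq i\leq D,\label{eq:modes}\\
\sup_{\sigma\in[\tau,\tau+L]}\|w\|_\sigma\leq C\Bigl(\alpha+\sum_{i\leq D}|\ell_i(w)(\tau+L)|\Bigr)\leq Ce^{\mu_1L}\alpha .\label{eq:norm}
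\end{gather}
\end{lemma}

\begin{proof}
Normalize $\alpha=1$, translate time so that $\tau=0$, and take any sequence with $\delta\leq\delta_1\to0$ and $r_m\geq1/\delta$. By \eqref{eq:crude} and interior estimates, a subsequence converges locally uniformly, for times in $[0,L]$, to a solution $w_\infty$ of $\partial_\tau w_\infty=\mathsf Lw_\infty$ on some $\Sigma\in\cS$. It satisfies $|w_\infty|\leq C(L)\langle y\rangle^q$, and $|w_\infty(\cdot,0)|\leq\langle y\rangle^q$. Thus $w_\infty$ is given by its eigenfunction expansion, and the numbers $\ell_i(w)$ converge to its coefficients. This proves \eqref{eq:modes}.

Let $E$ be $1$ plus the sum of the absolute values of the first $D$ coefficients at time $L$. A coefficient with $\mu_i>0$ is largest in absolute value at time $L$, and every other one is largest at time $0$. Hence $\|w_\infty(\cdot,\sigma)\|_{L^2}\leq CE$ on $[0,L]$. It follows that $|w_\infty|\leq CE$ on $\overline B_{\rho+1}$, by interior estimates for $\sigma\geq1$ and by \eqref{eq:crude} for $\sigma\leq1$. Here $C$ is independent of $L$. The same bound, with $2C$, holds on $\overline B_\rho$ far along the sequence. Now \eqref{eq:core} gives the first inequality in \eqref{eq:norm}, and \eqref{eq:modes} gives the second.
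\end{proof}

From now on, admissibility on an interval of length $L$ always refers to the error $\delta_1(L)$. The next lemma is a form of Simon's three-annulus principle \cite{Sim}; compare the invariant cones of \cite{SX1,SX2}.

\begin{lemma}\label{lem:cone}
There is $\vartheta_0>0$ with the following property. Let $g,\vartheta>0$ and $L\geq L_0(g,\vartheta)$. In Lemma~\ref{lem:linear}, suppose that $\alpha=\|w\|_\tau$, that $\mu_k\geq g$, and that $\mu_k-\mu_{k+1}\geq g$. Put $u=\sum_{i\leq k}|\ell_i(w)|$. If $u(\tau)\geq\vartheta\|w\|_\tau$, then
\[
u(\tau+L)\geq\tfrac12e^{\mu_kL}u(\tau),\qquad u(\tau+L)\geq2\vartheta_0\|w\|_{\tau+L}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:modes}, $u(\tau+L)\geq(e^{\mu_kL}-D/\vartheta)u(\tau)$, which gives the first inequality. By \eqref{eq:norm} and \eqref{eq:modes},
\[
\|w\|_{\tau+L}\leq Cu(\tau+L)+Ce^{(\mu_k-g)L}\|w\|_\tau\leq C\bigl(1+2\vartheta^{-1}e^{-gL}\bigr)u(\tau+L).
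\]
So any $\vartheta_0\leq1/(4C)$ will do.
\end{proof}

\subsection{Disjoint flows}

The distance between disjoint flows is controlled by its top coefficient.

\begin{lemma}\label{lem:positive}
Let $N,N'$ be $2\Lambda$-bounded in $B_{2R}$ on $[\tau_1/2-1,\tau_1]$, at distance at least $e^{-\tau_*}$ from each other. Suppose that on each subinterval of length two, $N$ is $\delta$-close to a member of $\cS$. Put $V=w[N,N']$ and $v=\inf_{N_{\tau_1}\cap\overline B_{\rho_0}}|V|$. If $\delta$ is small and $\tau_*$ is large, then
\[
\|V\|_{1,\tau_1-1}+\|V\|_{1,\tau_1}\leq Cv,\qquad v\leq C|\ell_1(V)(\tau_1)| ,
\]
for every $\Sigma\in\cS$ to which $N_{\tau_1}$ is $\delta$-close.
\end{lemma}

\begin{proof}
Apply \eqref{eq:core} from time $\tau_1/2$, with $\alpha=1$ and $\alpha'=e^{-2\tau_*}$, as \eqref{eq:outer} permits. Let $\sigma\in[\tau_1-2,\tau_1-1]$. Since $K\geq4/\eps$, the first two terms in the bracket are at most $Ce^{-2\tau_*}\leq v$. Since $K\geq K_0$, the third is at most $Cv$ by \eqref{eq:harnack}. This bounds $\|V\|_{1,\tau_1-1}$, and then \eqref{eq:crude} bounds $\|V\|_{1,\tau_1}$.

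By Lemma~\ref{lem:spectrum}, the part of the integral $\ell_1(V)$ over $B_{\rho_0-1}$ has absolute value at least $cv$. By the bound just proved, the part outside a large fixed ball has absolute value at most $cv/2$. For small $\delta$, the points of $N_{\tau_1}$ in that ball are joined by paths in $N_{\tau_1}\cap B_R$, so $V$ has one sign there. Hence $|\ell_1(V)|\geq cv/2$.
\end{proof}

We decrease $\vartheta_0$ so that $|\ell_1(V)(\tau_1)|\geq\vartheta_0\|V\|_{1,\tau_1}$ in this lemma.

\subsection{Absence of growing modes}

Call a rescaled flow $N$ \emph{trapped} if, for every $\tau\geq\tau_0$, it is $\Lambda$-bounded in $B_{\tau^a}$ at time $\tau$ and is $\delta/4$-close on $[\tau-2,\tau+1/\delta]$ to some member of $\cS$. Here $\tau_0$ is fixed after $\delta$ and before $\tau_*$.

Moving the center of the rescaling produces the \emph{translation fields}
\[
e^{\tau/2}\langle\xi,\nu\rangle+e^\tau\theta\langle\mathbf H,\nu\rangle,\qquad |\xi|+|\theta|\leq d .
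\]
They solve the Jacobi equation, and on a trapped flow they are bounded by $Ce^\tau$ in $B_R$ for all $\tau\geq\tau_1/2$.

Put $J=(\log\tau_*)^2$. Call a time $\tau$ \emph{quiet} for $N$ if
\[
F(N_\tau)-F(N_{\tau+J})\leq J^{-2}.
\]

\begin{proposition}\label{prop:nogrowth}
Let $0<\vartheta\leq\vartheta_0$. If $\delta$ is small, depending on $\vartheta$, and $\tau_*$ is large, the following holds. Let $N,N'$ be trapped, let $\tau\in[\tau_1,\tau_*]$, and let $N$ be $\delta/2$-close to $\Sigma\in\cS$ on $[\tau-1,\tau]$. Let $w$ be either a translation field of $N$, or $w=w[N,N']$ with $\|w\|_\tau\leq\eta^{1/2}$. Then
\begin{equation}\label{eq:nogrowth}
|\ell_i(w)(\tau)|\leq\vartheta\|w\|_\tau+\eta^2
\end{equation}
for $i=1$. If $w=w[N,N']$ and $\tau$ is quiet for $N$, then \eqref{eq:nogrowth} holds for every $i$ with $\mu_i\geq2\eps$.
\end{proposition}

\begin{proof}
Put $g=\min\{\kappa,\eps/(D+1)\}$, and choose $L'\geq L_0(g,\vartheta/2)$ with $e^{gL'}\geq4$. We take $\delta\leq\min\{\delta_1(L'),1/L'\}$ so small that $\epsilon(\delta)\leq\vartheta/2$ in \eqref{eq:switch}. In each case we suppose that \eqref{eq:nogrowth} fails and iterate Lemma~\ref{lem:cone} with step $L'$. During the iteration $\|w\|\geq c\eta^2$ and the time is $O(\tau_*)$, so \eqref{eq:outer} supplies the boundary condition for admissibility.

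\smallskip
\noindent\textbf{Case 1: $w$ is a translation field.}
Before each step, replace $\Sigma$ by a shrinker to which $N$ is $\delta/4$-close throughout that step. By \eqref{eq:switch} this costs at most a factor $2$ in $|\ell_1(w)|$. Lemma~\ref{lem:cone} with $k=1$ then restores the inequality $|\ell_1(w)|\geq\vartheta\|w\|$. In total, each step multiplies $|\ell_1(w)|$ by at least $\frac14e^{(1+2\kappa)L'}\geq e^{(1+\kappa)L'}$. At the end $\sigma$ of any step we get
\[
\eta^2e^{(1+\kappa)(\sigma-\tau)}\leq Ce^\sigma .
\]
This is false once $\sigma-\tau\geq2\tau_*/\kappa$.

\smallskip
\noindent\textbf{Case 2: $w=w[N,N']$ and $i=1$.}
By \eqref{eq:crude} and Lemma~\ref{lem:distance}, there is $c_1>0$, depending on $L'$ but not on $\delta$, such that $w$ is admissible in any step that starts with $\|w\|\leq c_1$. Iterate as in Case 1, with $u=|\ell_1(w)|$. Since $u$ starts above $\eta^2$ and at least doubles in each step, after $O(\log\tau_*)$ steps there is a first step $[\sigma-L',\sigma]$ with $\|w\|_\sigma>c_1$. For this step Lemma~\ref{lem:cone} gives
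\begin{equation}\label{eq:jump}
u(\sigma)-u(\sigma-L')\geq\tfrac12u(\sigma)\geq\vartheta_0c_1 .
\end{equation}
But each of $N$ and $N'$ is $\delta/4$-close to a fixed shrinker during the step. So each $\ell_i(w)$ changes by at most $C\delta$. For small $\delta$ this contradicts \eqref{eq:jump}.

\smallskip
\noindent\textbf{Case 3: $w=w[N,N']$ and $\tau$ is quiet.}
Let $\Phi=\mathbf H+y^\perp/2$. For a fixed $\zeta\in C^1_c(\R^{n+1})$,
\[
\frac d{d\sigma}\int_{N_\sigma}\zeta e^{-|y|^2/4}=\int_{N_\sigma}\bigl(D\zeta\cdot\Phi-\zeta|\Phi|^2\bigr)e^{-|y|^2/4}.
\]
By the monotonicity formula and the Cauchy--Schwarz inequality, the integral on the left varies by $O(J^{-1/2})$ on $[\tau,\tau+J]$. For $\Lambda$-bounded flows, weak closeness implies locally smooth closeness. Hence $N$ stays $\delta$-close to the same $\Sigma$ on $[\tau,\tau+J]$.

Some subinterval of $(\eps,2\eps)$ of length $\eps/(D+1)$ contains no eigenvalue of $\Sigma$. Let $k$ be the number of eigenvalues above it, and let $u=\sum_{i\leq k}|\ell_i(w)|$. Failure of \eqref{eq:nogrowth} gives $u(\tau)>\vartheta\|w\|_\tau+\eta^2$. Now argue as in Case 2, without changing $\Sigma$. The iteration takes time $O(\log\tau_*)<J$ and again ends in \eqref{eq:jump}.
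\end{proof}

\section{Parametrization of the singular points}\label{sec4}

Let $\{M^s\}$ be the foliation in Theorem~\ref{thm:main}. Let $I_0\subset[-1,1]$ be a finite set whose points are at least $e^{-\tau_*/4}$ apart. Suppose that for each $s\in I_0$ we are given a flow $\cM^s$ starting from $M^s$, and a point $X(s)$ in a fixed unit cube of $\R^d$, such that the rescaling $N^s$ of $\cM^s$ about $X(s)$ is trapped. Our aim is to bound the size of $I_0$. Put
\[
\vartheta=e^{-(\mu_*+1)L}.
\]

\subsection{Charts and cells}

A \emph{chart} is a map $\psi\in C^m(Q;\R^d)$ whose derivatives of orders $1,\dots,m$ are bounded by $1$. Given a chart, let $M^{s,z}$ be the rescaling of $\cM^s$ about $\psi(z)$. Suppose that these flows are $2\Lambda$-bounded in $B_{2R}$. We define three kinds of functions on $M^{s,z}\cap B_R$.
\begin{itemize}
\item For $z'$ near $z$, write $M^{s,z'}$ as the normal graph of $W(z')$ over $M^{s,z}$. For $1\leq|\beta|\leq m$ put $W_\beta=\partial^\beta_{z'}W|_{z'=z}$. When $|\beta|=1$ this is a translation field.
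\item For $s'\neq s$ put $V=w[M^{s,z},M^{s',z}]$.
\item Pull $w[M^{s,z'},M^{s',z'}]$ back to $M^{s,z}$ by the graph map, and let $\dot V$ denote any first partial derivative in $z'$ at $z'=z$.
\end{itemize}
Changing $z$ only translates the unrescaled flows. So at times $\tau\leq2\tau_*$, bounded geometry bounds all these functions, and their derivatives of any fixed order, by $e^{O(\tau_*)}$. Moreover $\dist(M^s,M^{s'})\geq c|s-s'|$, so the avoidance principle gives
\begin{equation}\label{eq:avoid}
|V|\geq\min\bigl\{ce^{\tau/2-\tau_*/4},\,1/(8\Lambda)\bigr\}\geq e^{-\tau_*}.
\end{equation}

\begin{definition}
A \emph{cell at time $\tau$} is a pair $(I,\psi)$, where $I\subset I_0$ and $\psi$ is a chart, such that for each $s\in I$ there is $z_s\in Q$ with $\psi(z_s)=X(s)$, and such that the following hold for all $s\in I$, $s'\in I\setminus\{s\}$ and $z\in Q$:
\begin{enumerate}[label=(\alph*)]
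\item $M^{s,z}$ is $2\Lambda$-bounded in $B_{2R}$ on $[\tau-2,\tau+6]$;
\item $\|W_\beta\|_{|\beta|,\tau}\leq\eta$ for $1\leq|\beta|\leq m$;
\item $\|V\|_{1,\tau}\leq\eta$, and $|\ell_1(V)(\tau)|\geq\vartheta_0\|V\|_{1,\tau}$ for every $\Sigma\in\cS$ to which $M^{s,z}_\tau$ is $\delta$-close;
\item $\|\dot V\|_{2,\tau}\leq\vartheta^2\|V\|_{1,\tau}$.
\end{enumerate}
A family of cells \emph{covers} a subset of $I_0$ if their sets $I$ do.
\end{definition}

Condition (d) says that the effect of changing $s$ is almost independent of $z$. It replaces differentiability in $s$.

To \emph{subdivide by a factor $p\geq1$} means to cut $Q$ into $\lceil p\rceil^d$ equal cubes and to parametrize each affinely by $Q$. This multiplies $z$-derivatives of order $j$ by at most $p^{-j}$.

\begin{lemma}\label{lem:initial}
The set $I_0$ is covered by $e^{2d\eps\tau_*+o(\tau_*)}$ cells at time $\tau_1$.
\end{lemma}

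\begin{proof}
Cover the unit cube by $O(e^{2d\tau_1})$ cubes of side $e^{-2\tau_1}$, with affine charts, and sort the parameters $s$ by the cube containing $X(s)$. On $[\tau_1/2-1,\tau_1+6]$, each $M^{s,z}$ differs from $N^s$ by $O(e^{-\tau_1})$ in $C^2$ in $B_{3R}$, and $W_\beta=O(e^{-\tau_1})$. This gives (a) and (b).

For each $s$ choose a point of $N^s_{\tau_1}\cap B_{\rho_0-1}$. Sort the parameters further by the cube containing this point in a grid of mesh $\eta^2$. The number of classes is polynomial in $\tau_*$. Within a class, Lemma~\ref{lem:positive} applies with $v=O(\eta^2)$, and gives (c).

Before rescaling, the functions $V$ for different $z$ are translates of each other. Therefore
\[
|\dot V|\leq Ce^{-\tau_1}\bigl(|V|+|\nabla V|+|\nabla^2V|\bigr).
\]
In $B_{3r_1/4}$, Lemma~\ref{lem:positive} and interior estimates for \eqref{eq:distance} bound the right side by $Ce^{-\tau_1}R^q\|V\|_{1,\tau_1}$. Outside $B_{3r_1/4}=B_{3r_2/2}$, it is $o(\|V\|_{1,\tau_1})\,\omega_2$ by \eqref{eq:outer} and \eqref{eq:avoid}. This gives (d).
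\end{proof}

\subsection{Refinement of a cell}

\begin{proposition}\label{prop:refine}
Choose $L$ large, then $\delta$ small, then $\tau_*$ large. If $(I,\psi)$ is a cell at a time $\tau\in[\tau_1,\tau_*]$, then $I$ is covered by at most $e^{CL}$ cells at time $\tau+L$. If $\tau$ is quiet for every $N^s$ with $s\in I$, then $e^{5d\eps L}$ cells suffice.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1. The flows remain smooth.}

Fix $s_0\in I$, and $\Sigma\in\cS$ to which $N^{s_0}$ is $\delta/4$-close on $[\tau-2,\tau+L]$. Integrate (b) with $|\beta|=1$ along segments in $Q$, and use (c). It follows that during $[\tau-1,\tau]$, each point $y\in B_{3r_1/4}$ of any $M^{s,z}$ lies within distance $C\eta\langle y\rangle^q=o(1)$ of any other $M^{s',z'}$. With \eqref{eq:outer}, this gives
\begin{equation}\label{eq:close}
\bigl\|w[N^s,N^{s'}]\bigr\|_{2,\tau}\leq C\eta,\qquad s,s'\in I .
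\end{equation}
Apply Lemma~\ref{lem:persistence} with $N=N^{s_0}$, $r=R/3$, and $L+6$ in place of $L$. Its ball contains $B_{3R}$ once $\sigma\geq6$, and (a) covers the earlier times. So every $M^{s,z}$ is $2\Lambda$-bounded in $B_{2R}$ on $[\tau-2,\tau+L+6]$, and is $\delta/2$-close to $\Sigma$ on $[\tau-1,\tau+L]$. In particular (a) holds at time $\tau+L$. We orient all these flows consistently with $\Sigma$, and use $\Sigma$ to define $\ell_i$.

\smallskip
\noindent\textbf{Step 2. Linearization.}

We claim that on $[\tau,\tau+L]$ the following functions are admissible:
\[
\begin{array}{c|cccc}
\text{function}&w[N^s,N^{s'}]&V&W_\beta&\dot V\\ \hline
\text{size}&C\eta&\|V\|_{1,\tau}&\eta&\vartheta^2\|V\|_{1,\tau}\\
\text{index}&2&1&|\beta|&2
\end{array}
\]
By \eqref{eq:outer}, \eqref{eq:avoid} and the bounds $e^{O(\tau_*)}$, the boundary condition holds in each case, and so does the condition on $f$ outside $B_{3r_j/2}$, where $j$ is the index. The first two functions are then admissible by Lemma~\ref{lem:distance} and \eqref{eq:crude}.

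A normal graph over $M^{s,z}$ satisfies
\[
\square W=(|A|^2+\tfrac12)W+\mathcal Q(W,\nabla W,\nabla^2W),
\]
where $\mathcal Q$ vanishes to second order at zero. Since $\square$ follows the normal trajectories of the unrescaled flow, $\mathcal Q$ involves only the local geometry of $M^{s,z}$, so its derivatives are bounded independently of $y$. Hence $W_\beta$ solves the Jacobi equation with a source $f_\beta$. The source is zero for $|\beta|=1$. For $|\beta|=j\geq2$ it is a polynomial with bounded coefficients, and with no constant or linear term, in the functions $W_{\beta'}$, $|\beta'|<j$, and their first two spatial derivatives.

Argue by induction on $j$. By \eqref{eq:norm}, those lower order functions are $O(\eta R^q)$ in $B_{r_{j-1}}$ on $[\tau-1,\tau+L]$. Apply interior estimates to them in increasing order of $|\beta'|$. This gives the same bound for their spatial derivatives in $B_{3r_{j-1}/4}=B_{3r_j/2}$ on $[\tau-\frac12,\tau+L]$. There $f_\beta=O(\eta^2R^{2q})=o(\eta)$, as required.

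Finally consider $\dot V$. In $B_{3r_1/4}$, \eqref{eq:norm} and interior estimates give
\[
|V|+|\nabla V|+|\nabla^2V|=O(R^q\|V\|_{1,\tau})=o(1).
\]
Write the last term of \eqref{eq:distance} as $S(\nabla V,\nabla V)/(1-|\nabla V|^2)$, pull the equation back by the graph map, and differentiate in $z'$. The terms in which the derivative falls on $V$ give \eqref{eq:linear} for $\dot V$, with $b=o(1)$ and $c=|A|^2+\frac12+o(1)$. In the other terms it falls on $S$, on the metric, or on the coefficients of $\square$. These derivatives are bounded by the $C^2$ norms of the translation fields of $M^{s,z}$ and $M^{s',z}$, so they are $O(\eta R^q)$. Each is multiplied by $V$, $\nabla V$ or $\nabla^2V$. Thus $f=O(\eta R^{2q})\|V\|_{1,\tau}=o(\|V\|_{1,\tau})$, and the claim is proved.

For $\sigma\in\{\tau,\tau+L\}$ define $P^\sigma(s,z)\in\R^D$ by
\[
P^\sigma_i(s,z)=\int_{\Sigma\cap B_{1/(2\delta)}}\mathsf d_{M^{s,z}}(y,\sigma)\,\varphi_i(y)\,e^{-|y|^2/4}.
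\]
The signed distance from a point $y$ near a hypersurface $N$ to the graph of a small function $W$ over $N$ is $\mathsf d_N(y)-W(\pi(y))$, up to terms at least quadratic in $W$. By the implicit function theorem, this expansion can be differentiated in a parameter. On $B_{1/\delta}$, all the functions in the table and their spatial derivatives are $O(\eta)$. Hence
\begin{equation}\label{eq:P}
\begin{aligned}
\partial_z^\beta P^\sigma_i(s,z)&=-\ell_i(W_\beta)(\sigma)+o(\eta),\\
P^\sigma_i(s',z)-P^\sigma_i(s,z)&=\ell_i(V)(\sigma)+o(\eta),\\
P^\sigma_i(s',z_{s'})-P^\sigma_i(s,z_s)&=\ell_i\bigl(w[N^s,N^{s'}]\bigr)(\sigma)+o(\eta).
\end{aligned}
\end{equation}
Likewise $\partial_z\bigl(\ell_1(V)\bigr)=\ell_1(\dot V)+o(\eta)$.

\smallskip
\noindent\textbf{Step 3. Splitting the set of leaves.}

Put $h_s=P^\tau_1(s,\cdot)$. By (b) and \eqref{eq:P}, its derivatives of orders $1,\dots,m$ are bounded by $C\eta$. At $z=z_s$, the functions $W_\beta$ with $|\beta|=1$ are translation fields of the trapped flow $N^s$. So Proposition~\ref{prop:nogrowth}, \eqref{eq:close} and \eqref{eq:P} give
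\begin{equation}\label{eq:critical}
|Dh_s(z_s)|\leq C\vartheta\eta,\qquad |h_s(z_s)-h_{s_0}(z_{s_0})|\leq C\vartheta\eta .
\end{equation}
By (c), (d) and the end of Step 2, the oscillation of $h_s-h_{s_0}$ on $Q$ is at most $C\vartheta^2\eta$. Interpolation with the bound on second derivatives gives $|D(h_s-h_{s_0})|\leq C\vartheta\eta$. Combining this with \eqref{eq:critical}, we obtain
\[
|Dh_{s_0}(z_s)|\leq C\vartheta\eta,\qquad
\sup_Q\bigl|h_s-h_{s_0}-h_{s_0}(z_{s_0})+h_{s_0}(z_s)\bigr|\leq C\vartheta\eta .
\]
The first inequality says that all the numbers $h_{s_0}(z_s)$ are almost critical values of a single function. The second says that $h_{s_0}(z_s)$ determines $h_s$ up to $C\vartheta\eta$. By Lemma~\ref{lem:sard}, we can split $I$ into at most
\[
C\vartheta^{-d/m}\leq Ce^{d\eps L}
\]
classes, in each of which $\sup_Q|h_s-h_{s'}|\leq C\vartheta\eta$.

Fix one class $I'$. For $s\neq s'$ in $I'$, (c) and \eqref{eq:P} give $\|V\|_{1,\tau}\leq C\vartheta\eta$. So for large $L$, \eqref{eq:norm} yields
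\begin{equation}\label{eq:Vsmall}
\|V\|_{1,\tau+L}\leq Ce^{\mu_*L}\vartheta\eta\leq\eta .
\end{equation}
Lemma~\ref{lem:cone} with $k=1$, followed by \eqref{eq:switch}, gives the rest of (c) at time $\tau+L$. That lemma also gives $\|V\|_{1,\tau+L}\geq ce^{\mu_1L}\|V\|_{1,\tau}$. Comparing with \eqref{eq:norm} for $\dot V$, we find
\begin{equation}\label{eq:distortion}
\|\dot V\|_{2,\tau+L}\leq C\vartheta^2\|V\|_{1,\tau+L}.
\end{equation}

\noindent\textbf{Step 4. Renewing the chart.}

Let $\Gamma=e^{2\eps L}$ if $\tau$ is quiet for all $N^s$ with $s\in I$, and $\Gamma=e^{\mu_*L}$ otherwise. Put $G_s=P^{\tau+L}(s,\cdot)$, and fix $s_1\in I'$. We claim that
\begin{equation}\label{eq:sublevel}
\sup_Q|G_s-G_{s_1}|\leq C\eta,\qquad |G_{s_1}(z_s)-G_{s_1}(z_{s_1})|\leq C\Gamma\eta\qquad(s\in I').
\end{equation}
The first bound follows from \eqref{eq:Vsmall} and \eqref{eq:P}. Given the first, the second reduces to $|\ell_i(w)(\tau+L)|\leq C\Gamma\eta$ for $w=w[N^{s_1},N^s]$. This follows from \eqref{eq:close} and \eqref{eq:modes}, except in the quiet case with $\mu_i\geq2\eps$. There Proposition~\ref{prop:nogrowth} gives $|\ell_i(w)(\tau)|\leq C\vartheta\eta$, and \eqref{eq:modes} applies again.

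By \eqref{eq:norm} and \eqref{eq:P}, the derivatives of $G_s$ of order $m$ are bounded by $Ce^{\mu_*L}\eta$. Subdivide by the factor $e^{\eps L}$. Since $m\eps\geq\mu_*$, on each new cube these derivatives are bounded by $C\eta$. By interpolation and \eqref{eq:sublevel}, $\|G_s-G_{s_1}\|_{C^m}\leq C\eta$ there.

On each new cube, apply Lemma~\ref{lem:YG} to $(G_{s_1}-G_{s_1}(z_{s_1}))/(C\Gamma\eta)$. Altogether we obtain at most $Ce^{d\eps L}$ maps $\phi:Q\to Q$ with derivatives of orders $1,\dots,m$ bounded by $1$. By \eqref{eq:sublevel}, their images contain every $z_s$ with $s\in I'$. Moreover,
\begin{equation}\label{eq:newchart}
|\partial^\beta(G_s\circ\phi)|\leq C\Gamma\eta,\qquad 1\leq|\beta|\leq m,\quad s\in I' .
\end{equation}

Let $\widetilde W_\beta$ be the functions $W_\beta$ defined by $\psi\circ\phi$. By the chain rule, $\widetilde W_\beta$ is a linear combination, with coefficients bounded by $C$, of the $W_{\beta'}$ with $|\beta'|\leq|\beta|$. So it is admissible of size $C\eta$ and index $|\beta|$, and the first line of \eqref{eq:P} holds for it, with $P^\sigma(s,\phi(\cdot))$ on the left. By \eqref{eq:newchart} and the first inequality in \eqref{eq:norm},
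\[
\|\widetilde W_\beta\|_{|\beta|,\tau+L}\leq C\Gamma\eta .
\]
The derivatives of $\psi\circ\phi$ are bounded by $C$, and \eqref{eq:distortion} persists with a larger $C$.

Subdivide once more, by a factor $C\Gamma$. The resulting maps are charts, and they satisfy (b) and (d) at time $\tau+L$. Conditions (a) and (c) do not depend on the parametrization. Pair each chart with the set of $s\in I'$ for which $X(s)$ lies in its image. This produces cells that cover $I'$. Summing over the classes $I'$, the number of cells is at most $Ce^{2d\eps L}\Gamma^d$. Since $C$ is independent of $L$, the proposition follows.
\end{proof}

\begin{corollary}\label{cor:count}
For large $\tau_*$, the set $I_0$ has at most $e^{8d\eps\tau_*}$ elements.
\end{corollary}

\begin{proof}
Consider the times $\tau_1+iL\leq\tau_*$, where $i=0,1,\dots$. The function $F(N^s_\tau)$ is nonincreasing, with values in $[0,\lambda_0]$. So at most $2\lambda_0J^3$ of these times fail to be quiet for $N^s$. Sort the parameters $s$ by this exceptional set of times. There are at most $(\tau_*+1)^{2\lambda_0J^3}=e^{o(\tau_*)}$ classes.

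For each class, start with Lemma~\ref{lem:initial} and apply Proposition~\ref{prop:refine} until the time exceeds $\tau_*$. The exceptional times contribute a factor $e^{O(J^3)}=e^{o(\tau_*)}$. So $I_0$ is covered by $e^{7d\eps\tau_*+o(\tau_*)}$ cells at a time later than $\tau_*$. At that time \eqref{eq:avoid} gives $|V|\geq1/(8\Lambda)$, which is incompatible with (c). Hence each of these cells contains at most one parameter.
\end{proof}

\section{Genericity of cylindrical singularities}\label{sec5}

Fix a metric that induces weak convergence of Radon measures on $\R^{n+1}$. For an integer $j\geq2$, let $\cZ_j$ be the set of closed embedded hypersurfaces that admit a flow, and a point $X=(x_0,t_0)$ in its spacetime support, such that $|x_0|\leq j$, $1/j\leq t_0\leq j$, and for all $\tau>j$:
\begin{enumerate}[label=(\roman*)]
\item $M^X_\tau$ is $j$-bounded in $B_{\tau^{1/2+1/j}}$;
\item $M^X_\tau$ has distance at least $1/j$ from $\cG$.
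\end{enumerate}

Let $X$ be a weakly Type I singular point that is not cylindrical. No limit of $M^X_\tau$ is a multiplicity one hyperplane, by unit regularity. Hence no limit lies in the compact set $\cG$. By Lemma~\ref{lem:separation}, the initial hypersurface belongs to some $\cZ_j$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to show that each set $Z_j=\{s:M^s\in\cZ_j\}$ has Hausdorff dimension zero. Let $\lambda_0$ bound the entropies of the leaves. Put $\Lambda=j$ and $a=\frac12+\frac1j$. Let $\cS$ be the set of nonempty $j$-bounded shrinkers at distance at least $1/j$ from $\cG$. For each $s\in Z_j$, choose a flow $\cM^s$ and a point $X(s)$ as in the definition of $\cZ_j$, and let $N^s$ be the rescaled flow.

Fix $\eps\in(0,\frac14)$, and choose $L$ and $\delta$ as in Proposition~\ref{prop:refine}. By (i), (ii) and the monotonicity formula, every sequence of time translates of $N^s$, with shifts tending to infinity, subconverges locally smoothly to a static member of $\cS$. So $N^s$ is trapped for some $\tau_0=\tau_0(s)$. Thus $Z_j$ is a countable union of sets $Z'$, on each of which $\tau_0$ is fixed and $X(s)$ lies in a fixed unit cube.

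By Corollary~\ref{cor:count}, for all large $\tau_*$, every $e^{-\tau_*/4}$-separated subset of $Z'$ has at most $e^{8d\eps\tau_*}$ elements. So $Z'$ has upper box dimension at most $32d\eps$, and hence $\dim_{\mathcal H}Z_j\leq32d\eps$. Since $Z_j$ does not depend on $\eps$, we may let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
Each $\cZ_j$ is closed under smooth convergence. Indeed, after passing to a subsequence, the flows and the points $X$ converge. The limit point lies in the support, by upper semicontinuity of density, and (i) and (ii) pass to the limit.

Every closed embedded hypersurface is a leaf of the foliation by its nearby parallel hypersurfaces. By the preceding proof, arbitrarily close leaves lie outside $\cZ_j$. So each $\cZ_j$ is nowhere dense, and the complement of $\bigcup_j\cZ_j$ is the required residual set. Finally, under the bound $|A|^2\leq C/(T-t)$, every singular point at time $T$ is weakly of Type I.
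\end{proof}

\end{document}
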